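\documentclass[aps,prb,onecolumn,11pt,notitlepage]{revtex4-1}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\TC}{\mathsf{TC}^0}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Constant-Depth and One-Qubit Algorithms for Finding Polynomial Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum phase estimation has been proposed as a way to find $b$ bits of a root of a degree-$n$ polynomial with $O(\log n)$ qubits, at a cost of $O(2^b n\log n)$ gates per postselected trial. We show that all complex roots of any polynomial with Gaussian integer coefficients, with their multiplicities and exact first $b$ binary digits, can be computed by uniform threshold circuits of constant depth and polynomial size. Root finding is therefore complete for the class $\TC$, as was previously known for bounded degree. It follows that logarithmic classical memory suffices, and that a single qubit can produce every digit with certainty using polynomially many gates. For every $\varepsilon>0$, the size of the constant-depth circuits can be made to grow with the precision only as $b^{1+\varepsilon}$. No assumption on root separation or conditioning is needed. The algorithm rests on an inequality showing that distinct roots, however close, are distinguished by the coarse phases of the derivatives of the polynomial.
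\end{abstract}

\maketitle

\section{Introduction}

Solving a polynomial equation is among the oldest tasks of computation. There is no general formula in radicals beyond degree four, so one asks for $b$ bits of each root of a polynomial of degree $n$. The sequential cost of this task is well understood, since the algorithm of Pan is nearly optimal~\cite{Pan02}. The memory and the parallel time that it requires have been less clear.

Tansuwannont, Limkumnerd, Suwanna and Kalasuwan~\cite{TLSK} proposed to save memory with a quantum computer. They apply iterative phase estimation to the companion matrix and obtain a circuit with $O(\log n)$ qubits and $O(2^b n\log n)$ gates. Their method needs an eigenvector or a root of dominant modulus, and the gate count refers to one postselected trial. For an eigenvalue in the unit disc, their formulas for the probabilities $P_0$ and $P_1$ bound the success probability of the first iteration by $n^{-2^{b-1}}$. Later quantum eigensolvers for non-normal matrices~\cite{Shao,LowSu,LinShang,ZWY} avoid a loss of this size, but their costs are polynomial in $2^b$ and depend on the conditioning of the matrix.

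On the classical side, root finding takes polylogarithmic parallel time~\cite{Neff,NeffReif,Pan96}. The best classification known to us places it in the $\#\mathsf L$ hierarchy, which gives log-squared depth and memory; it was not known to lie even in $\mathsf{GapL}$, the class of the determinant (see the account in Ref.~\onlinecite{Jerabek}, following Allender~\cite{Allender}). Je\v{r}\'abek~\cite{Jerabek} proved that for each \emph{fixed} degree the roots can be found by threshold circuits of constant depth. For growing $n$ his circuits have depth $O(n)$ and size exponential in $n$.

The aim of this paper is to remove the restriction on the degree. For an arbitrary polynomial with $\tau$-bit coefficients, we find all roots to $b$ bits in each of the following ways:
\begin{enumerate}
\item[(i)] by uniform threshold circuits of constant depth and size $(n\tau b)^{O(1)}$ (Theorem~\ref{thm:main});
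\item[(ii)] in polynomial time with $O(\log(n\tau b))$ classical bits of memory, or without error on one qubit (Corollary~\ref{cor:space});
\item[(iii)] in constant depth with $(n\tau)^{O(1)}b^{1+\varepsilon}$ gates, by threshold circuits or by exact quantum circuits with fan-out (Theorem~\ref{thm:size}).
\end{enumerate}

The two subsections below recall the earlier work that we use. Section~II constructs the algorithm and proves (i). Section~III treats memory and gate counts, proves (ii) and (iii), and compares them with earlier bounds. Section~IV concludes.

\subsection{Threshold Circuits for Exact Arithmetic}

A threshold circuit consists of NOT gates and of AND, OR and majority gates with unbounded fan-in. We write $\TC$ for the functions computed by DLOGTIME-uniform threshold circuits of constant depth and polynomial size. This class is closed under a constant number of compositions and under parallel application to polynomially many arguments. Every $\TC$ function has logspace-uniform circuits of fan-in two and logarithmic depth, and is computable in deterministic logarithmic space~\cite{BIS}.

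Comparison, sorting and iterated addition of binary integers are in $\TC$. By the theorem of Hesse, Allender and Barrington~\cite{HAB}, so are iterated multiplication and division with remainder, and division is complete for the class. Iterated products of dense integer polynomials in a bounded number of variables reduce to integer products: substitute large powers of two for the variables and read the coefficients from blocks of digits. Treating $i$ as one more variable, and storing rationals as unreduced fractions, extends this to coefficients in $\mathbb Q(i)$.

Thus $\TC$ contains iterated sums and products, powers with unary exponents, derivatives, substitution and coefficient extraction for such polynomials. A rational function is stored as a numerator and a denominator, without cancellation. Any constant number of these stages keeps all degrees and bit lengths polynomial.

\subsection{Derivative Signs for Labeling Real Roots}

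By Thom's lemma, distinct real roots of a real polynomial give different sign patterns to its derivatives~\cite{CosteRoy}. Two recent proofs that the existential theory of the reals lies in the counting hierarchy, posted by Meiburg~\cite{Meiburg} and by OpenAI~\cite{OpenAI}, use these patterns to select a real root without locating it. Both approximate the sign function by geometric products of the kind introduced by Newman~\cite{Newman} and by Beigel, Reingold and Spielman~\cite{BRS}. The second compresses the pattern to a short label with weights reduced modulo a small prime, and the first also constructs labels that are approximately integers. We use all of these devices. We also use the constant-depth computation of symmetric functions of roots developed by Andrews and Wigderson~\cite{AW}, whose uniform Boolean versions appear in Refs.~\onlinecite{AGS,Meiburg}.

In those two proofs the labels serve to decide sign conditions at real roots. Such a decision gives one bit about a root, and bisection with it takes $b$ sequential steps. We instead read all $b$ bits at once from a sum over the roots. This requires labels that are distinct and accurate at every \emph{complex} root, and Lemmas~\ref{lem:phase}--\ref{lem:label} supply them.

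\section{Algorithm for Finding Polynomial Roots}

The input is a precision $b\ge1$, written in unary, and the binary coefficients of
\begin{equation}
p(x)=a_nx^n+\dots+a_1x+a_0,\qquad a_j\in\mathbb Z[i],\quad |a_j|\le2^\tau,\quad a_n\ne0,
\end{equation}
where $n\ge2$ and $\tau\ge1$. Rational coefficients are covered by clearing denominators. The \emph{root-finding problem} is to list the distinct roots $z$ in lexicographic order of $(\re z,\im z)$, giving for each its multiplicity and the integers $\lfloor2^b\re z\rfloor$ and $\lfloor2^b\im z\rfloor$.

We shall construct a rational function that takes distinct roots close to distinct small integers. From it we obtain a filter that is almost $1$ at one root and almost $0$ at the others. The trace of $x$ times this filter, evaluated at the companion matrix, then gives the root.

\subsection{Companion Matrix and Traces}

The polynomial $q(x)=a_n^{n-1}p(x/a_n)$ is monic and lies in $\mathbb Z[i][x]$. Its roots $w_1,\dots,w_n$, listed with multiplicity, are $a_n$ times those of $p$. Cauchy's bound for $p$ gives $|w_j|\le R:=2^{\tau+1}$. Put $K=n^2(n+\tau+2)$. For $1\le m\le n$ and every $j$,
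\begin{equation}\label{eq:range}
q^{(m)}(w_j)=0\qquad\text{or}\qquad 2^{-K}\le|q^{(m)}(w_j)|\le2^K .
\end{equation}
Indeed, differentiating the product of linear factors gives $|q^{(m)}(w_j)|\le n^m(2R)^{n-m}\le2^{K/n}$. The product of the nonzero values is, up to sign, a coefficient of $\prod_j(y-q^{(m)}(w_j))\in\mathbb Z[i][y]$. It therefore has modulus at least $1$, which gives the lower bound.

Call a fraction $f=A/B$ with $A,B\in\mathbb Q(i)[x]$ \emph{regular} if $B$ vanishes at no $w_j$. For regular $f$ define
\begin{equation}
\Tr f=\sum_jf(w_j),\qquad \chi_f(y)=\prod_j\bigl(y-f(w_j)\bigr),\qquad \|f\|=\max_j|f(w_j)| .
\end{equation}
These are the trace, characteristic polynomial and spectral radius of $f(C_q)$, where $C_q$ is the companion matrix. The next lemma is essentially known~\cite{AW,AGS,Meiburg}.

\begin{lemma}\label{lem:trace}
Given $q$ and $f$, one can decide in $\TC$ whether $f$ is regular and, if it is, compute $\chi_f$ and $\Tr f$ exactly.
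\end{lemma}

\begin{proof}
Let $\tilde q(t)=t^nq(1/t)=\prod_j(1-w_jt)$. As formal series,
\begin{equation}
\sum_{k\ge1}\Tr(x^k)\,t^k=-\frac{t\,\tilde q'(t)}{\tilde q(t)}=-t\,\tilde q'(t)\sum_{l\ge0}\bigl(1-\tilde q(t)\bigr)^l .
\end{equation}
Only terms with $l<k$ contribute to $t^k$. Hence the power sums, and by linearity the trace of any polynomial $G$, are computable in $\TC$. The coefficients of $G$ may be polynomials in a second variable $y$. Writing $[t^n]$ for the coefficient of $t^n$, we have
\begin{equation}
\prod_jG(w_j)=[t^n]\prod_j\bigl(1+tG(w_j)\bigr)
=[t^n]\sum_{l=0}^n\frac1{l!}\left(\sum_{k=1}^n\frac{(-1)^{k-1}}{k}\Tr(G^k)\,t^k\right)^{l}.
\end{equation}
Apply this to $G=yB-A$. The coefficient of $y^n$ in the result is $\prod_jB(w_j)$, which decides regularity. Dividing by it gives $\chi_f$, whose coefficient of $y^{n-1}$ is $-\Tr f$.
\end{proof}

We can also certify that a regular $f$ is small at all roots. Write $\chi_f=y^n+c_1y^{n-1}+\dots+c_n$, and say that $f$ \emph{passes at level} $\eta$ if $|c_k|\le(\eta/2)^k$ for all $k$. For rational $\eta>0$ this is a $\TC$ test, and
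\begin{equation}\label{eq:test}
\|f\|\le\frac{\eta}{2n}\quad\Longrightarrow\quad f\text{ passes at level }\eta\quad\Longrightarrow\quad\|f\|<\eta .
\end{equation}
The first implication follows from $|c_k|\le n^k\|f\|^k$. For the second, $|y|\ge\eta$ gives $\sum_k|c_ky^{-k}|<1$, so $\chi_f(y)\ne0$.

\subsection{Phase Separation of the Roots}

For nonzero $u,v\in\mathbb C$, let $\angle(u,v)\in[0,\pi]$ be the angle between them. Set $\angle(u,v)=\pi$ if exactly one of them is zero, and $\angle(0,0)=0$. With $\sgn0=0$, in every case
\begin{equation}\label{eq:angle}
\angle(u,v)=\text{measure of }\bigl\{\varphi\in[0,\pi):\ \sgn\re(e^{i\varphi}u)\ne\sgn\re(e^{i\varphi}v)\bigr\}.
\end{equation}
Averaging Thom's lemma over $\varphi$ gives a complex version of it. Averaging over directions is a familiar way to obtain complex Rolle-type inequalities, such as the one for the Voorhoeve index~\cite{NY}.

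\begin{lemma}\label{lem:phase}
If $w\ne w'$ are roots of a complex polynomial $q$ of degree $n$, then
\begin{equation}\label{eq:phase}
\sum_{m=1}^{n-1}\angle\bigl(q^{(m)}(w),\,q^{(m)}(w')\bigr)\ge\pi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta=w'-w$, and for real $t$ put $g_\varphi(t)=\re\bigl(e^{i\varphi}q(w+t\delta)\bigr)$. This real polynomial vanishes at $0$ and $1$, and has degree exactly $n$ for all but one $\varphi\in[0,\pi)$. Fix such a $\varphi$.

Suppose that $\sgn g_\varphi^{(m)}(0)=\sgn g_\varphi^{(m)}(1)$ for all $1\le m<n$. We show by descending induction that each $g_\varphi^{(m)}$ with $1\le m\le n$ has a constant nonzero sign on $[0,1]$. This is clear for $m=n$. If it holds for $m+1$, then $g_\varphi^{(m)}$ is strictly monotone on $[0,1]$. Its end values are thus not both zero, so their common sign is nonzero and holds throughout the interval. The case $m=1$ makes $g_\varphi$ strictly monotone, contradicting $g_\varphi(0)=g_\varphi(1)$.

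Hence the sets $\Phi_m=\{\varphi:\sgn g_\varphi^{(m)}(0)\ne\sgn g_\varphi^{(m)}(1)\}$, for $1\le m<n$, cover $[0,\pi)$ except for at most one point. Now $g_\varphi^{(m)}(t)=\re\bigl(e^{i\varphi}\delta^mq^{(m)}(w+t\delta)\bigr)$, and multiplication by $\delta^m$ preserves angles. By (\ref{eq:angle}), the measure of $\Phi_m$ is the $m$th term of (\ref{eq:phase}).
\end{proof}

Equality holds for quadratics. The bound involves neither $|w-w'|$ nor the size of the coefficients, so $O(\log n)$ bits of each phase are enough to tell all roots apart.

\subsection{Circuit Design for Labeling the Roots}

We use the following parameters, which depend only on $n$:
\begin{equation}
\begin{gathered}
J=2n^2,\qquad M=8J(n-1),\qquad Q_0=Mn^2,\qquad \Lambda=MQ_0,\\
\eta=\frac1{16\Lambda},\qquad N=5J\left\lceil\log_2\frac{48n}{\eta}\right\rceil .
\end{gathered}
\end{equation}
Let $\mathcal D$ be the set of the $8J$ Gaussian integers $\zeta$ with $\max(|\re\zeta|,|\im\zeta|)=J$. The arguments of neighboring points of $\mathcal D$ differ by at most $1/J$. Define
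\begin{equation}
P(v)=\prod_{k=-K}^{2K}(2^k+v)^N,\qquad S(v)=\frac{P(v)-P(-v)}{P(v)+P(-v)} .
\end{equation}

The first block of the circuit forms, in parallel, the $M$ fractions
\begin{equation}
f_{m,\zeta}(x)=S\bigl(\zeta\,q^{(m)}(x)\bigr),\qquad 1\le m<n,\quad\zeta\in\mathcal D .
\end{equation}
Each is meant to approximate $\sgn\re(\zeta q^{(m)}(x))$ at the roots. It may fail badly, because $S$ has poles on the imaginary axis. The circuit therefore keeps a fraction $f$ only if it is regular and $f^3-f$ passes at level $\eta$, and replaces it by $0$ otherwise. Call the resulting list $f_1,\dots,f_M$.

\begin{lemma}\label{lem:sign}
For each $l$ and each root $w$ of $q$ there is a unique $\sigma_l(w)\in\{-1,0,1\}$ with $|f_l(w)-\sigma_l(w)|<4\eta$. Distinct roots have distinct vectors $(\sigma_1(w),\dots,\sigma_M(w))$.
\end{lemma}

\begin{proof}
By (\ref{eq:test}), the product of the distances from $f_l(w)$ to $-1$, $0$ and $1$ is less than $\eta$. The two larger distances are at least $1/2$ each, so the smallest is less than $4\eta<1/2$. This proves the first statement.

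Let $w\ne w'$ be roots. We first find a direction that separates them and stays clear of all the poles. By Lemma~\ref{lem:phase}, some $m$ has $\angle(q^{(m)}(w),q^{(m)}(w'))\ge\pi/n$. Write $u_j=q^{(m)}(w_j)$, and call an angle $\varphi$ \emph{critical} if $\re(e^{i\varphi}u_j)=0$ for some nonzero $u_j$. Modulo $\pi$ there are at most $n$ critical angles, and the angles within $2/J$ of them have measure at most $4n/J=2/n<\pi/n$. By (\ref{eq:angle}), some $\varphi$ at distance more than $2/J$ from all critical angles gives different signs to $\re(e^{i\varphi}q^{(m)}(w))$ and $\re(e^{i\varphi}q^{(m)}(w'))$.

Choose $\zeta\in\mathcal D$ with argument within $1/J$ of $\varphi$. Replacing $e^{i\varphi}$ by $\zeta$ changes none of the signs. Moreover, by (\ref{eq:range}) and $1\le|\zeta|\le2^K$, each nonzero $v=\zeta u_j$ satisfies
\begin{equation}
2^{-K}\le|v|\le2^{2K},\qquad |\re v|\ge|v|\sin\frac1J\ge\frac{|v|}{2J}.
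\end{equation}

We next estimate $S$ at these values. Suppose $\re v>0$. Then $|2^k-v|\le|2^k+v|$ for all $k$. One factor of $P$ has $c=2^k$ with $c\le|v|<2c$, and for it
\begin{equation}
\left|\frac{c-v}{c+v}\right|^2=1-\frac{4c\re v}{|c+v|^2}\le1-\frac1{2J}\,\frac{4c|v|}{(c+|v|)^2}\le1-\frac4{9J}.
\end{equation}
So $\theta=P(-v)/P(v)$ satisfies $|\theta|\le e^{-N/(5J)}\le\eta/(48n)$. The denominator $P(v)(1+\theta)$ of $S(v)$ is nonzero, and
\begin{equation}
|S(v)-1|=\frac{2|\theta|}{|1+\theta|}\le\frac{\eta}{12n}.
\end{equation}
The case $\re v<0$ is symmetric, since the numerator of $S$ is odd and its denominator is even. At $v=0$ the denominator is positive and $S(0)=0$.

Thus $f=f_{m,\zeta}$ is regular and lies within $\eta/(12n)$ of $\sgn\re(\zeta u_j)$ at every $w_j$. This gives $\|f^3-f\|\le6\cdot\eta/(12n)=\eta/(2n)$, so $f$ is kept, by (\ref{eq:test}). Its values of $\sigma$ at $w$ and $w'$ differ.
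\end{proof}

The second block compresses the sign vectors. For every integer $Q$ with $1\le Q\le Q_0$ it forms the regular fraction $h_Q$ below, to which we associate an integer label $\ell_Q(w)$:
\begin{equation}
h_Q=\sum_{l=1}^M(3^{l-1}\bmod Q)\,f_l,\qquad \ell_Q(w)=\sum_{l=1}^M(3^{l-1}\bmod Q)\,\sigma_l(w).
\end{equation}

\begin{lemma}\label{lem:label}
For every $Q\le Q_0$ and every root $w$, we have $|\ell_Q(w)|\le\Lambda$ and $|h_Q(w)-\ell_Q(w)|\le1/4$. For some $Q\le Q_0$, distinct roots have distinct labels.
\end{lemma}

\begin{proof}
The weights sum to at most $\Lambda$, and $4\eta\Lambda=1/4$, which gives both bounds. Put $I(w)=\sum_l3^{l-1}\sigma_l(w)$. Balanced ternary expansions are unique, so Lemma~\ref{lem:sign} gives $0<|I(w)-I(w')|<4^M$ for $w\ne w'$. The product $\Delta$ of these absolute differences, over unordered pairs of distinct roots, satisfies $1\le\Delta<2^{Q_0}$.

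The least common multiple of $1,\dots,Q_0$ is at least $2^{Q_0}$ whenever $Q_0\ge7$, by a theorem of Nair~\cite{Nair}. Hence some $Q\le Q_0$ does not divide $\Delta$, and so divides none of the differences. Since $\ell_Q(w)\equiv I(w)\pmod Q$, its labels are distinct.
\end{proof}

\subsection{Polynomial Root-finding by Filtered Traces}

The precision has played no part so far. It enters in the last block, which recovers a root from a weighted power sum, in the manner of contour-integral root finders~\cite{DL}.

\begin{theorem}\label{thm:main}
The root-finding problem, with the degree as part of the input, is in $\TC$.
\end{theorem}

\begin{proof}
\emph{Approximation.} We first find the roots to within $2^{-s}$, for a given unary $s$. Put $r=s+\tau+n+4$. For all $Q\le Q_0$ and all integers $\ell$ with $|\ell|\le\Lambda$, form
\begin{equation}
F_{Q,\ell}=\frac1{1+\bigl(2(h_Q-\ell)\bigr)^{2r}} .
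\end{equation}
By Lemma~\ref{lem:label}, $|2(h_Q(w)-\ell)|$ is at most $1/2$ if $\ell_Q(w)=\ell$, and at least $3/2$ at every other root. Thus $F_{Q,\ell}$ is regular, and its value is within $2^{1-r}$ of $1$ in the first case and of $0$ in the second. Let $\mu_{Q,\ell}$ be the number of indices $j$ with $\ell_Q(w_j)=\ell$. Then
\begin{equation}\label{eq:filter}
|\Tr F_{Q,\ell}-\mu_{Q,\ell}|\le n2^{1-r}<\frac12,\qquad
\Bigl|\Tr(xF_{Q,\ell})-\sum_{j:\,\ell_Q(w_j)=\ell}w_j\Bigr|\le nR\,2^{1-r}\le2^{-s}.
\end{equation}

Compute all these traces by Lemma~\ref{lem:trace}, and round to obtain every $\mu_{Q,\ell}$ exactly. Select the least $Q$ that maximizes the number of $\ell$ with $\mu_{Q,\ell}>0$. By Lemma~\ref{lem:label}, this maximum is the number of distinct roots. Each such $\ell$ therefore belongs to exactly one root $z$ of $p$, whose multiplicity is $\mu_{Q,\ell}$. Since $|a_n|\ge1$, (\ref{eq:filter}) gives
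\begin{equation}
\left|z-\frac{\Tr(xF_{Q,\ell})}{a_n\,\mu_{Q,\ell}}\right|\le2^{-s}.
\end{equation}

\emph{Exact digits and order.} Let $\xi,\xi'$ be real or imaginary parts of roots $w/a_n$ and $w'/a_n$ of $p$. Put $D=2|a_n|^2$, $V_b=2^{b+3\tau+4}$ and $\gamma_b=V_b^{-2n^4}$. The number $D\xi$ equals $w\bar a_n+\bar wa_n$ or $-i(w\bar a_n-\bar wa_n)$. It is an algebraic integer whose conjugates have modulus at most $2^{2\tau+2}$. Both $D\xi$ and $D\xi'$ lie in $\mathbb Q(i,w,\bar w,w',\bar w')$, a field of degree at most $2n^4$.

Let $c=\lfloor2^b\xi\rfloor+1$, so that $|c|\le2^{b+\tau+2}$. The conjugates of $D(c-2^b\xi)$ are bounded by $V_b$, and those of $D(\xi-\xi')$ by $V_0$. A nonzero algebraic integer has norm of modulus at least $1$, and $2^bD\le V_b$. It follows that
\begin{equation}\label{eq:gap}
2^{-b}c-\xi\ge\gamma_b,\qquad\text{and}\qquad \xi=\xi'\ \text{ or }\ |\xi-\xi'|\ge\gamma_0 .
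\end{equation}
Take $s=s_b:=2n^4(b+3\tau+4)+3$, so that each approximation $\tilde\xi$ is within $\gamma_b/8$ of $\xi$. Then $\xi<\tilde\xi+\gamma_b/2<\xi+\gamma_b$, and (\ref{eq:gap}) gives
\begin{equation}\label{eq:floor}
\lfloor2^b\xi\rfloor=\bigl\lfloor2^b(\tilde\xi+\gamma_b/2)\bigr\rfloor .
\end{equation}
Also $\xi=\xi'$ exactly when $|\tilde\xi-\tilde\xi'|<\gamma_0/2$, and otherwise the approximations have the correct order. So the roots can be sorted.

\emph{Depth and size.} The algorithm has seven stages: forming $q$, forming the $f_{m,\zeta}$, testing them, forming the $h_Q$, forming the $F_{Q,\ell}$, taking traces, and preparing the output. The parameters $K,M,N,Q_0,\Lambda,r$ are polynomially bounded. Each stage is therefore a bounded composition of operations from Section~I\,A and Lemma~\ref{lem:trace}, applied in parallel to polynomially many arguments. The whole algorithm is in $\TC$.
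\end{proof}

\section{Discussions}

We now compare the algorithm with earlier ones, first by the number of bits and qubits and then by the number of gates.

In Ref.~\onlinecite{TLSK} the coefficients are not stored in the quantum register; they set the angles of rotation gates. We count qubits in the same way, but let the input act only through gates $X^y$, where $X$ is the NOT gate and $y$ is one classical input bit. The other gates are $X$, the Hadamard gate $H$, the phase gate $T=\mathrm{diag}(1,e^{i\pi/4})$ and $T^\dagger$.

\begin{corollary}\label{cor:space}
The root-finding problem can be solved
\begin{enumerate}
\item[(a)] deterministically, in polynomial time and with $O(\log(n\tau b))$ bits of work space;
\item[(b)] with probability one, by $(n\tau b)^{O(1)}$ gates on a single qubit, which is measured and reset once per output bit. The instruction sequence depends only on $n,\tau,b$ and can be generated in logarithmic space.
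\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:main} and Section~I\,A. For (b) we use the one-qubit form of Barrington's theorem~\cite{Barrington}, due to Ablayev, Moore and Pollett~\cite{AMP} (see also Ref.~\onlinecite{CKP}), and recall its proof.

By Theorem~\ref{thm:main}, each output bit has a uniform formula of depth $O(\log(n\tau b))$ over NOT and binary AND. To each subformula $\alpha$ we assign a gate sequence $U_\alpha$ that equals $X^\alpha$ up to a global phase:
\begin{equation}
U_y=X^y,\qquad U_{\neg\alpha}=XU_\alpha,\qquad U_{\alpha\wedge\beta}=H\bigl(U_\alpha TU_\beta T^\dagger\bigr)^2H .
\end{equation}
If $\alpha=0$ or $\beta=0$, the square is a multiple of the identity. If $\alpha=\beta=1$, then $XTXT^\dagger=e^{i\pi Z/4}$ with $Z=\mathrm{diag}(1,-1)$, so the square is a multiple of $Z$, and $HZH=X$. Measuring $U_\alpha|0\rangle$ thus gives $\alpha$ with certainty. The length grows by a constant factor per level, so it is polynomial. A generator needs $O(1)$ bits per level to record its position.
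\end{proof}

Part (b) reduces the $O(\log n)$ qubits of Ref.~\onlinecite{TLSK} to one, replaces $2^b$ by a polynomial in $b$, and needs no postselection. Part (a) shows that $O(\log n)$ \emph{classical} bits suffice whenever $\tau$ and $b$ are polynomial in $n$. In this range, root finding with $O(\log n)$ qubits is therefore not an asymptotic saving over classical memory.

We turn to the number of gates. To make it almost linear in $b$, we apply Theorem~\ref{thm:main} at low precision and refine the roots by an iteration of very high order. The long numbers are multiplied by the standard Fourier method~\cite{SS} with a large radix; similar trade-offs for threshold circuits go back to Reif and Tate~\cite{RT}. Below, constant factors in size and fan-in bounds may depend on $d$ or $\varepsilon$, while exponents written $O(1)$ are absolute.

\begin{lemma}\label{lem:long}
Fix $d\ge1$. Let $k\ge2$ be a power of two and let $W\le k^d$. The sum and the product of $k$ Gaussian integers of $W$ bits have logspace-uniform threshold circuits of depth $O(d)$, with $Wk^{O(1)}$ wires and fan-in $k^{O(1)}$.
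\end{lemma}

\begin{proof}
A $\TC$ operation on $k^{O(1)}$ bits costs $k^{O(1)}$ wires and constant depth. Two long integers can be added or subtracted by a carry-lookahead tree of arity $k$ and height $O(d)$, with such an operation at each node. To add $k$ nonnegative integers, cut them into blocks of $k$ bits and add corresponding blocks. Each block sum has at most $2k$ bits, so the even block sums concatenate to one integer and the odd ones to another. Add these two. Positive and negative terms, and real and imaginary parts, are summed separately.

For the product, write each factor as the value at $2$ of a polynomial of degree less than $W$, whose coefficients have real and imaginary parts in $\{-1,0,1\}$. The product of these polynomials has degree less than $kW$ and coefficients bounded by $(2W)^k$. Let $L\le k^2W$ be the least power of $k$ with $L\ge kW$. The radix-$k$ fast Fourier transform of length $L$ has at most $d+1$ layers, in which each value is a sum of $k$ earlier values multiplied by roots of unity. Transform the factors, multiply pointwise, and transform back.

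Carry out this computation with $\nu$ fractional bits, the roots of unity being generated in logarithmic space from their power series. All exact values are at most $L(2W)^k$, and the factors of each pointwise product are at most $2W$. Hence each of the $O(d)$ layers turns an error $e\le1$ into at most $2^{O(dk\log k)}(e+2^{-\nu})$. Some $\nu=O(d^2k\log k)$ makes the final error less than $1/2$, so rounding recovers the coefficients. This takes $O(dkL)$ operations on $k^{O(1)}$ bits.

We may take $\nu$ to exceed the bit length of the coefficients. To evaluate the product polynomial at $2$, group its coefficients by sign and by index modulo $\nu$. Each group concatenates to one long integer, and the $O(\nu)$ resulting integers are added as above.
\end{proof}

\begin{theorem}\label{thm:size}
For every fixed $\varepsilon\in(0,1]$, the root-finding problem has logspace-uniform threshold circuits of depth $O(\varepsilon^{-2})$ with $(n\tau)^{O(1)}b^{1+\varepsilon}$ wires. It is also solved with probability one by quantum circuits of depth $O(\varepsilon^{-2})$ and size $(n\tau)^{O(1)}b^{1+\varepsilon}$, built from one-qubit gates and unbounded fan-out gates.
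\end{theorem}

\begin{proof}
Fix $d$, and let $k$ be the least power of two with $k\ge\max(n,\tau,b^{1/d})$. Let $z$ be a root of $p$ of multiplicity $\mu$. It is a simple root of $g=p^{(\mu-1)}$, and $g'(z)=a_n^{\mu+1-n}q^{(\mu)}(a_nz)$. With $\Gamma=2^{2K}$, (\ref{eq:range}) gives $|g'(z)|\ge1/\Gamma$. On the disc $|x-z|\le1$, every derivative of $p$ is bounded by $(n+1)!\,2^\tau(R+1)^n\le\Gamma$.

Call a pair $(u,v)$ \emph{$s$-accurate} if $|u-z|\le2^{-s}$ and $|vg'(z)-1|\le2^{-s}$. Put $s_*=16K+12$. Theorem~\ref{thm:main} at precision $O(K)$, followed by one division per root, gives the order of the roots, their multiplicities, and an $s_*$-accurate dyadic pair for each. This costs $k^{O(1)}$ wires.

Suppose $(u,v)$ is $s$-accurate with $s\ge s_*$. Put
\begin{equation}
G(t)=v\,g(u+t),\qquad E(t)=t-G(t),\qquad t_0=z-u,\qquad\rho=2^{-s/2}.
\end{equation}
We have $|v|\le2\Gamma$ and $|t_0|\le\rho^2$. On the circle $|t|=\rho$ we have $|t-t_0|\le2\rho\le1$, so Taylor's formula at $z$ gives
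\begin{equation}
|E(t)|\le|t_0|+|1-vg'(z)|\,|t-t_0|+\tfrac12|v|\,\Gamma\,|t-t_0|^2\le6\Gamma^2\rho^2\le2^{-s/4}\rho .
\end{equation}
By Rouch\'e's theorem, $t_0$ is the only zero of $G$ inside the circle. On the circle, $1/G=\sum_{j\ge0}E^j/t^{j+1}$. Integrating $tG'/G$ and $1/G$ around it yields
\begin{equation}
z-u=\sum_{j\ge0}[t^j]\bigl(tG'E^j\bigr),\qquad \frac1{vg'(z)}=\sum_{j\ge0}[t^j]E^j .
\end{equation}
Since $|tG'|\le2\Gamma^2\rho\le1$ on the circle, Cauchy's estimate bounds the $j$th term of either series by $2^{-sj/4}$. The terms with $j>4k$ therefore sum to at most $2^{-sk}/4$. Define
\begin{equation}\label{eq:step}
u'=u+\sum_{j=0}^{4k}[t^j]\bigl(tG'E^j\bigr),\qquad v'=v\sum_{j=0}^{4k}[t^j]E^j .
\end{equation}
Then $|u'-z|\le2^{-sk}/4$ and $|v'g'(z)-1|\le2^{-sk}/2$. After rounding to $sk+2K+2$ fractional bits, the pair $(u',v')$ is $sk$-accurate.

Repeat this step until $s$ first reaches $s_b$. Because $s_b\le bk^{O(1)}\le k^{d+O(1)}$, there are $O(d)$ steps, and all numbers have $bk^{O(1)}$ bits. The right sides of (\ref{eq:step}) are polynomials in $u,v$ of degree $O(nk)$ with Gaussian integer coefficients. These coefficients are computed from $g$ in $\TC$ with $k^{O(1)}$ wires. Evaluating the polynomials takes sums of $k^{O(1)}$ products of $k^{O(1)}$ long numbers. By Lemma~\ref{lem:long}, applied with a fixed power of $k$, one step costs depth $O(d)$ and $bk^{O(1)}$ wires. One more long addition gives the exact digits by (\ref{eq:floor}).

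Treating all roots in parallel, we obtain depth $O(d^2)$, fan-in $k^{O(1)}$, and $bk^{O(1)}=(n\tau)^{O(1)}b^{1+O(1/d)}$ wires. Takahashi and Tani~\cite{TT} showed that a threshold function of $m$ bits is computed exactly, in constant depth and size $m^{O(1)}$, by one-qubit and fan-out gates. Substituting their circuit for each gate, and copying bits by fan-out, multiplies the size by $k^{O(1)}$. Both statements follow on taking $d$ to be a large enough multiple of $\lceil1/\varepsilon\rceil$.
\end{proof}

Theorem~\ref{thm:main} settles the complexity class of root finding. For positive integers $a$ and $c$, the larger root of $ax^2-cx$ is $c/a$. The problem thus contains integer division and is complete for $\TC$. The exponent of $b$ in Theorem~\ref{thm:size} is within $\varepsilon$ of the best possible, since the output has at least $b$ bits. Table~\ref{tab} collects the comparisons.

\begin{table}[h]
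\caption{Resources for finding roots to $b$ bits. Different rows are attained by different implementations.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{lll}
Resource & Earlier bound & This paper\\
\hline
Qubits & $O(\log n)$, postselected~\cite{TLSK} & $1$, exact\\
Classical work space & $O(\log^2(n\tau b))$~\cite{Allender,Jerabek} & $O(\log(n\tau b))$\\
Threshold depth at polynomial size & polylogarithmic~\cite{Neff,NeffReif,Pan96} & $O(1)$\\
Size at constant threshold depth & $(\tau b)^{O(n)}$, fixed $n$ only~\cite{Jerabek} & $(n\tau)^{O(1)}b^{1+\varepsilon}$, all $n$\\
\end{tabular}
\end{ruledtabular}
\end{table}

The gains concern memory and depth, and, relative to phase estimation, the dependence on precision. The powers of $n$ in our bounds are large and have not been optimized. They exceed the factor $n\log n$ in a single trial of Ref.~\onlinecite{TLSK}, and Pan's algorithm~\cite{Pan02} remains faster on a sequential machine with enough memory.

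\section{Conclusion}

We have shown that the roots of an arbitrary polynomial, with their multiplicities and exact binary digits, can be found by uniform threshold circuits of constant depth. The phases of the derivatives give each root a short label, and traces of rational functions of the companion matrix turn that label into as many digits as required. As a result, root finding needs only logarithmic classical memory or a single qubit, and it can be done in constant depth with a number of gates almost linear in the precision. It remains open whether constant depth or logarithmic memory can be combined with a cost that is also nearly optimal in the degree.

\end{document}
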